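# A generic endomorphism of projective space is determined by its fixed-point multipliers

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $n\ge2$ and $d\ge2$, a generic endomorphism of $\mathbb P^n_{\mathbb C}$ of degree $d$ is determined up to conjugacy by the multipliers at its fixed points. We also determine the generic rank of the Baum–Bott map for foliations by curves of degree $d\ge2$ on $\mathbb P^n$, $n\ge3$.

## 1. Introduction

Let $\mathcal M_d^n$ be the moduli space of endomorphisms of $\mathbb P^n$ of degree $d$. The *fixed-point spectrum* of $f$ is the multiset of characteristic polynomials of $Df$ at the fixed points. Guillot and Ramírez [GR] ask to what extent it determines $f$.

**Known results.** For $n=1$, the multipliers of all cycles determine a generic map up to finitely many choices (McMullen [M]), and in fact uniquely (Ji–Xie [JX]). Periods one and two suffice (Zhang [Z]). Fixed points alone do not suffice if $d\ge3$.

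For $n\ge2$, the results on the whole moduli space give only finiteness.

- Gauthier, Taflin and Vigny [GTV] proved generic finiteness using all periods.
- Gorbovickis and Taflin [GT] proved it using any one period $\ge4$ (period $\ge5$ if $n=d=2$).
- For fixed points, Guillot [G2, G3] proved generic finiteness when $n=d=2$. The number of choices is at most $240$ by Lins Neto [LN]. Determining it is left open in [GR], where uniqueness is proved among quadratic maps with an invariant line.

Hutz [H] treats some special families. To my knowledge, generic uniqueness was not known for any $n\ge2$, even using all periods.

**Theorem A.** *Let $n\ge2$ and $d\ge2$. There is a dense Zariski open set $\mathcal U\subset\mathcal M_d^n$ with the following property. If $[f]\in\mathcal U$, then every endomorphism of degree $d$ with the same fixed-point spectrum as $f$ is conjugate to $f$.*

Thus the fixed-point multiplier map is birational onto its image.

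The Baum–Bott map of a foliation by curves records the eigenvalues at each singular point, up to a common factor at that point. Its generic rank was known on $\mathbb P^2$ (Lins Neto–Pereira [LP]), and for $d=2$ with $n$ even (Komatsudani-Quispe [K]).

**Theorem B.** *Let $n\ge3$ and $d\ge2$. The generic fibre of the Baum–Bott map on foliations by curves of degree $d$ on $\mathbb P^n$ is a finite union of $\mathrm{PGL}_{n+1}$-orbits.*

**Method.** We start from the argument of Ilyashenko and Moldavskis [IM], which goes back to Guillot [G2]. One tests the spectral map at a vector field with many invariant lines. There the Camacho–Sad formula obstructs isospectral deformations that break the lines. We apply this near the power map, which is also the base point in [GT].

To obtain uniqueness, we show that the variety of spectra has a distinguished ruling by linear spaces, and that the ruling determines the map. This step is in the spirit of generic Torelli theorems [D].

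We use the Camacho–Sad formula [CS], the Euler–Jacobi formula and the hard Lefschetz theorem [GH], and, for $n=2$, the following result.

**Theorem LP** [LP]. *For $d\ge2$, the Baum–Bott map on foliations of degree $d$ on $\mathbb P^2$ has generic rank $d^2+d$.*

## 2. Notation and a reduction

Put $V=\mathbb C^{n+1}$ and $e=d-1$. Let $S_k$ be the space of forms of degree $k$ on $V$, and put $s=\dim S_e$. Write elements of $W=S_d^{\,n+1}$ as vector fields. The radial field is $R=\sum x_i\partial_i$ and the power map is $\Pi=\sum x_i^d\partial_i$.

A generic $F\in W$ defines an endomorphism $f$ with $N=1+d+\dots+d^n$ fixed points. Lift each to $p\in V$ with $F(p)=p$. The lift is unique up to an $e$-th root of unity. Let $A_p$ be the map induced by $DF(p)-I$ on $V/\mathbb Cp$. It represents $Df-I$. Up to a factor, it is also the linear part of the foliation defined by $F$.

Generically, each $A_p$ has simple nonzero eigenvalues and nonzero trace. Indeed, for $F=(x_1^d,\dots,x_n^d,x_0^d)$ the eigenvalues are $d\zeta-1$ with $\zeta^{n+1}=1$, $\zeta\ne1$. We label fixed points locally. A dot denotes the derivative in a direction $w\in W$.

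For generic $F$, **no nonzero form of degree $\le d$ vanishes at all the fixed points**. It suffices to check this at $\Pi$. There such a form would be a linear combination of the $x_i^d-x_i$, hence zero.

Define
$$K_F=\{w:\text{ at each }p,\ \dot u/u\text{ is the same for all eigenvalues }u\text{ of }A_p\},$$
$$T_F=S_eR+\{[F,X]:X\text{ linear}\}\subset K_F .$$
Theorem B is the assertion that $K_F=T_F$ generically. The space $T_\Pi$ is spanned by $S_eR$, the fields $x_i^d\partial_i$, and the fields $(dx_i^ex_k-x_k^d)\partial_i$ with $i\ne k$. Its dimension is $s+(n+1)^2$, the largest possible. So $T_F$ varies continuously near $\Pi$.

For $g\in S_e$ put
$$\hat g=\big(g(p)/\operatorname{tr}A_p\big)_p\in\mathbb C^N,\qquad C_F=\{\hat g:g\in S_e\}.$$
Then $\dim C_F=s$. Replacing $F$ by $F+hR$ divides both $A_p$ and $g(p)$ by $1+h(p)$ (compare [G1]). So this operation preserves the eigenvalue ratios and every $\hat g$. It follows that $\dot{\hat g}\in C_F$ for $w\in T_F$.

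Since $\operatorname{div}F(p)=d+n+\operatorname{tr}A_p$, the vector
$$y(F)=\widehat{\operatorname{div}F}\in C_F$$
depends only on the labelled spectrum. Moreover $y(F+hR)=y(F)+(d+n)\hat h$.

**Lemma 1.** *If Theorem A fails, there is a biholomorphism $\Phi$ between nonempty open subsets of $W$ such that $F$ and $\Phi(F)$ always have the same labelled spectrum and are never conjugate.*

*Proof.* The isospectral nonconjugate pairs form a constructible subset of $W\times W$. Split it into finitely many smooth irreducible pieces.

Suppose no piece dominates both factors. Then the spectrum map is injective on a dense open subset of $\mathcal M_d^n$. The image of the complement has smaller dimension. Removing the preimage of its closure gives Theorem A.

So some piece dominates both factors. At a general point, take a submanifold whose tangent space is complementary to the kernels of both projections. It is the graph of $\Phi$. After shrinking, one labelling works throughout. ∎

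Assume from now on that $\Phi$ exists, and write $G=\Phi(F)$. After shrinking, $F$ and $G$ are generic, and the codimension $k$ of $C_F\cap C_G$ in $C_F$ is constant. Put $D=\{g\in S_e:\hat g\in C_G\}$, where hats refer to $F$. Since $y(F)=y(G)$, we have $\operatorname{div}F\in D$.

**Lemma 2.** *There is a $k$-dimensional subspace $U\subset K_F/T_F$ such that $\dot{\hat g}\in C_F+C_G$ for all $w\in U$ and $g\in D$.*

*Proof.* Consider the family $F_h=\Phi^{-1}(G+hR)$ for small $h\in S_e$. Its eigenvalue ratios are constant, so its tangent vectors $w$ lie in $K_F$. The spaces $C_{F_h}\cap C_G$ have constant dimension. Differentiating a section of this bundle gives $\dot{\hat g}\in C_F+C_G$ for $g\in D$.

As $w$ varies, $\dot y$ runs through $C_G$. The linear map $w\mapsto\dot y\bmod C_F$ therefore has rank $k$ on these tangent vectors, and it kills $T_F$. ∎

Section 3 excludes $k=0$. Sections 4 and 5 show that $K_F=T_F$ if $d=2$ or $n\ge3$, which excludes $k>0$. Section 6 excludes $k>0$ in the remaining case $n=2$, $d\ge3$.

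## 3. The case $k=0$

Put $m=\dim S_d$. General vectors $p_1,\dots,p_r\in V$, taken modulo $\mathrm{GL}(V)$, define a point of $\mathrm{Gr}(n+1,r)$ by evaluation of linear forms. For $r\ge s$, evaluation of $S_e$ gives a rational map
$$\Sigma_r:\mathrm{Gr}(n+1,r)\dashrightarrow\mathrm{Gr}(s,r).$$

**Lemma 3.** *If $n,e\ge2$, then $\Sigma_{m-1}$ is generically an immersion.*

*Proof.* Let $\delta(r)$ be the generic dimension of $\ker d\Sigma_r$. This kernel is
$$\{X\in\operatorname{End}(\mathrm{Sym}^eV):Xp_j^e\in p_j^{e-1}V\text{ for all }j\}/\mathfrak{gl}(V).$$
An $X$ that is tangent to the whole Veronese cone lies in $\mathfrak{gl}(V)$. Adding a general point therefore gives
$$\delta(r+1)\le\max(\delta(r)-1,0).\tag{1}$$

Order the exponents $\beta_1,\dots,\beta_s$ of degree $e$ by a generic weight $\omega$ very close to $(0,1,\dots,1,2-\epsilon)$, with $\epsilon>0$ small. Call $(0,1,\dots,1,2)\cdot\beta$ the *level* of $\beta$. The first $n+1$ monomials are the $x_0^{e-1}x_i$, whose exponents are independent.

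Give the coordinate $x_i(p_j)$ the weight $j\omega_i$. By the rearrangement inequality, the Plücker coordinate of $\Sigma_r$ indexed by $j_1<\dots<j_s$ has leading monomial $\prod_a p_{j_a}^{\beta_a}$.

Let $r=s+l$ with $n+1\le l\le s$. Changing one index from $j$ to $j+1$ produces ratios of Plücker coordinates with leading monomials $p_j^\beta/p_{j+1}^\beta$, for every $\beta$ in the *window*
$$B_j=\{\beta_a:j-l<a\le j\},\qquad 1\le j<r.$$
Rational functions with independent leading exponents are algebraically independent. Also $\sum_j\min(|B_j|,n+1)=\dim\mathrm{Gr}(n+1,r)$. Hence
$$\delta(s+l)\le\sum_j\big(\min(|B_j|,n+1)-\operatorname{rank}B_j\big).\tag{2}$$

*Case $n\ge3$, $(n,e)\ne(3,2)$.* A linear hyperplane contains at most $h=\binom{n+e-1}{n-1}$ exponents. Indeed, if it contains any, two coefficients of its equation differ, and the other $n-1$ coordinates then determine the exponent.

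Take $l=h+1$, so that full windows span. The last $n$ exponents are independent. The last $n+\binom n2+1$ span, as they include that of $x_0x_n^{e-1}$. So $\delta(s+l)\le\binom n2$. We conclude by (1), because
$$m-1-s-l=\tbinom{n+e-1}{n-2}-2\ge\tbinom n2.$$

*Case $(n,e)=(3,2)$.* Take $l=6$ and the order
$$x_0^2,\ x_0x_1,\ x_0x_2,\ x_0x_3,\ x_1^2,\ x_1x_2,\ x_2^2,\ x_1x_3,\ x_2x_3,\ x_3^2 .$$
Only the final windows of lengths $4,5,6$ contribute to (2), each by one. So $\delta(16)\le3$ and $\delta(19)=0$.

*Case $n=2$, $e\ge3$.* Take $l=e$. Each level has at most $\lfloor e/2\rfloor+1<e$ elements, and the singleton levels are $0,1,2e-1,2e$. Two exponents of one level and one of another level are independent. So only the window of the last three exponents contributes to (2). Thus $\delta(s+e)\le1$, and $m-1=s+e+1$.

*Case $n=e=2$.* Here $m-1=9$. Take $p_j=(1,\zeta^j,\zeta^{3j})$ with $\zeta$ a primitive ninth root of unity. The kernel of the differential splits into variations $\dot p_j=\zeta^{tj}\operatorname{diag}(c)p_j$. The condition on $c$ is that $c\cdot\beta=0$ whenever $(0,1,3)\cdot\beta+t\in\{5,7,8\}$ modulo $9$. For $t=0,\dots,8$ the solution spaces have dimensions $3,1,1,1,0,0,1,1,1$. The total is $9=\dim\mathfrak{gl}(V)$. ∎

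**Proposition 4.** *The case $k=0$ is impossible.*

*Proof.* Let $p_j$ and $q_j$ be corresponding lifted fixed points of $F$ and $G$. The traces agree and $C_F=C_G$. So there is $\Theta_F\in\mathrm{GL}(\mathrm{Sym}^eV)$ with $\Theta_Fp_j^e=q_j^e$ for all $j$. We claim that $\Theta_F=\mathrm{Sym}^eL$ for some $L\in\mathrm{GL}(V)$. This is clear if $e=1$, so let $e\ge2$.

Number the points so that evaluation at $p_1,\dots,p_m$ is an isomorphism on $S_d$. The equations $F(p_j)=p_j$ then show that $p_1,\dots,p_m$ are local coordinates on $W$. We have
$$\Sigma_{m-1}(p_1,\dots,p_{m-1})=\Sigma_{m-1}(q_1,\dots,q_{m-1}).$$
By Lemma 3, the left side has rank $\dim\mathrm{Gr}(n+1,m-1)$ as a function of general $F$. Hence $\Sigma_{m-1}$ is an immersion at $(q_j)$ too.

Now fix $p_1,\dots,p_{m-1}$ and move $p_m$ to a nearby $p$. Write $q_j(p)$ and $\Theta_p$ for the resulting data. By immersivity there is $L_p\in\mathrm{GL}(V)$ with $q_j(p)=L_pq_j$ for $j<m$. The $p_j^e$ with $j<m$ span $\mathrm{Sym}^eV$, so $\Theta_p=\mathrm{Sym}^eL_p\circ\Theta_F$. Therefore
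$$\Theta_F\,p^e=(L_p^{-1}q_m(p))^e$$
for all $p$ in an open set. Thus $\Theta_F$ preserves the Veronese cone, which proves the claim.

Consequently $Lp_j$ equals $q_j$ up to an $e$-th root of unity. So $L^{-1}GL$ fixes every $p_j$, and therefore equals $F$. This contradicts Lemma 1. ∎

## 4. Equations at the power map

A lifted fixed point $p$ of $\Pi$ has $e$-th roots of unity as coordinates on its support $J$. The map $A_p$ equals $e$ on the tangent space of the coordinate subspace $\mathbb P^J$. It equals $-1$ on the normal directions $\partial_l$, $l\notin J$. Let $H_p(w)$ be the block diagonal part of $A_p^{-1}\dot A_p$.

Call $\psi\in W$ *regular* if both blocks of every $H_p(\psi)$ have simple eigenvalues. For such $\psi$, the spectral projectors of $A_p$ for $\Pi+t\psi$ converge, as $t\to0$, to those of the blocks. Hence every limit of $K_{\Pi+t\psi}$ lies in
$$K(\psi)=\{w:\text{each }H_p(w)\text{ has equal diagonal entries in the block eigenbasis of }H_p(\psi)\}.$$
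In particular $T_\Pi\subset K(\psi)$. **If $K(\psi)=T_\Pi$ for one regular $\psi$, then $K_F=T_F$ generically.**

A *term* $(\mu,c)$ is a field $x^\mu\sum c_ix_i\partial_i$ with $|\mu|=e$, of one of two kinds. Either $\mu\ge0$ and $c$ is arbitrary, or the only negative entry of $\mu$ is $\mu_i=-1$ and $c\in\mathbb C\mathbf e_i$. Every $w$ is a sum of terms with distinct exponents.

Fix $j\in J$. Use the chart $x_j=1$ with basis $x_l\partial_l$ for $l\in J\setminus j$ and $\partial_l$ for $l\notin J$. The perturbed map is
$$x_l\mapsto x_l^d+t(w_l-x_l^dw_j)+O(t^2).$$
If $\operatorname{supp}\mu\subset J$, differentiation gives, for $l,l'$ in the same block,
$$H_p(\mu,c)_{ll'}=x^\mu(p)\big[(c_l-c_j)\mu_{l'}/e-\delta_{ll'}c_l\big].\tag{3}$$
If $\operatorname{supp}\mu\not\subset J$, and either $e\ge2$ or $\mu\ge0$, the term contributes only off-diagonal entries of the normal block.

A *Lotka–Volterra* (LV) field is $\psi=\sum a_{ij}x_j^e\,x_i\partial_i$. For such a field, $H_p(\psi)$ depends only on $J$ and its normal block is diagonal. For $j\in J$, column $j$ of $(a_{ij})$ contributes $-\operatorname{diag}(a_{lj})_{l\ne j}$ in the chart $x_j=1$.

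Choose any ordering of the indices, and scale generic columns so that each dominates the later ones. The eigenbasis at $J$ then tends to the coordinate basis of the chart $j=\min J$. So generic LV fields are regular. For $e\ge2$, the equations of $K(\psi)$ tend by (3) to
$$\sum_{\operatorname{supp}\mu\subset J}x^\mu(p)\,(c_l-c_j)(e-\mu_l)\ \text{ is independent of }l\ne j,\qquad j=\min J.\tag{$E_J$}$$

Let $e\ge2$. For an LV field the equations split according to the *class* of $\mu$ modulo $e$, by independence of characters. Within a class we may put $x^\mu(p)=1$. The classes are:

1. The trivial class, consisting of the $e\mathbf e_j$.
2. The *root classes*, consisting of the $\mathbf e_k-\mathbf e_i+e\mathbf e_j$ for fixed $i\ne k$. For $e=2$, the pairs $(i,k)$ and $(k,i)$ give the same class.
3. Single exponents with $0\le\mu_l\le e-2$ for all $l$. Call $\mu$ *interior* if all $\mu_l>0$.
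4. The sets $\{\rho-e\mathbf e_i:i\in I\}$, where $0\le\rho_l\le e-1$, $|\rho|=2e$, and $I=\{i:\rho_i=e-1\}\neq\emptyset$.

**Lemma 5.** *Let $e\ge2$ and let $\psi$ be a generic LV field. Only the following classes can contribute to $K(\psi)/T_\Pi$:*

- *interior exponents, each with dimension at most one;*
- *the class $\rho=(1,1,1,1)$ when $(n,e)=(3,2)$;*
- *when $n=2$, the root classes and the classes of type 4 with $|I|\ge2$.*

*Proof.* By semicontinuity it suffices to solve the equations $(E_J)$. We may use a different ordering for each class.

*Type 1.* For the term $(e\mathbf e_j,c)$, equation $(E_{\{j\}})$ says that the $c_l$ with $l\ne j$ are equal. So the term lies in $T_\Pi$.

*Type 2, $n\ge3$.* Put $i,k$ last. Modulo $T_\Pi$, the field is
$$((e-1)\mathbf e_i+\mathbf e_k,\,c)+\sum_{j\ne i,k}x_j^e\,(b_jx_k\partial_i+b_j'x_i\partial_k),$$
where $b'_j=0$ unless $e=2$. By $(E_{\{i,k\}})$, the $c_l$ with $l\ne i,k$ are equal. Subtract a radial field to make them zero. For every $J\supsetneq\{i,k\}$, some index $l\notin\{i,k,\min J\}$ gives the value zero in $(E_J)$. Hence
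$$c_i+d\sum_{j\in J\setminus\{i,k\}}b_j=0,\qquad (e-1)c_k+d\sum_{j\in J\setminus\{i,k\}}b'_j=0.$$
There are at least two indices $j\neq i,k$, so all the unknowns vanish.

*Type 3.* Normalize $c_0=0$. The equation with full support gives
$$c_l=t/(e-\mu_l)\qquad(l\ge1).\tag{4}$$
If $\mu$ is not interior, order the indices so that $\mu_0=0$. Comparing $l=0$ and $l=2$ in $(E_{\{1,\dots,n\}})$ gives $t(e-\mu_1+\mu_2)=0$. So $t=0$.

*Type 4.* Let $a_i$, $i\in I$, be the coefficients. If two indices lie outside $I$, put one of them first. The equation with full support then gives $a_i=0$ for all $i$.

Otherwise $n(e-1)\le2e$. For $n\ge3$ this leaves $\rho=(1,1,1,1)$, $(0,2,2,2)$ and $(0,1,1,1,1)$. In the last two cases, full support gives $a_1=\dots=a_n=t$. Comparing $l=0$ and $l=2$ in $(E_{\{1,\dots,n\}})$ then gives $-et=et$. ∎

## 5. The equality $K_F=T_F$ for $d=2$ or $n\ge3$

In each case we find a regular $\psi$ with $K(\psi)=T_\Pi$.

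**The case $d=2$, $n\ge2$.** Let $\psi$ be a generic LV field and $w\in K(\psi)$. Modulo $T_\Pi$, remove the monomials $x_j^2\partial_l$ with $l\ne j$. The equations at the coordinate vertices then put the LV part of $w$ in $T_\Pi$. What remains is $\sum b_{l,jk}x_jx_k\partial_l$, with $j<k$ and $l\ne j,k$.

At the point with support $\{j,k\}$, the tangential entry of $H_p(w)$ is zero. For $l\ne j,k$ we have $\dot x_l=b_{l,jk}$, so the $l$-th diagonal entry is $-2b_{l,jk}$. Hence all the $b_{l,jk}$ vanish.

**The case $n=d=3$.** Put $\eta_a=\sum_ia_i(x_0x_1x_2x_3/x_i)\partial_i$. Take $\psi=\psi_0+\eta_a$, with $\psi_0$ a generic LV field and all $a_i$ small and nonzero. Then $K(\psi)$ is invariant under even numbers of sign changes of the coordinates. Its nontrivial isotypic components consist of root classes. They lie in $T_\Pi$ by Lemma 5 and semicontinuity.

An invariant element is an LV field plus some $\eta_{a'}$. The equations at the vertices put the LV part in $T_\Pi$. At a point where exactly $x_k$ and $x_l$ vanish, the tangential entry of $H_p(\eta_{a'})$ is zero. So the equations force $\operatorname{tr}(H_p(\psi)H_p(\eta_{a'}))=0$, that is, $a_ka'_l+a_la'_k=0$. This holds for all $k\ne l$, so $a'=0$.

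**The remaining cases with $n\ge3$.** By Lemma 5 only interior exponents remain. We may assume that they exist, so $e\ge n+1$. We perturb a generic LV field $\psi$ in the direction
$$\eta=g\,x_2\partial_2,\qquad g\in S_e,\quad\partial_1g=\ell^{e-1},\quad \ell=x_0+\dots+x_n.$$

Write $K(\psi)=\ker\Lambda_\psi$, where $\Lambda_\psi(w)$ lists the differences of the diagonal entries. Let $\Lambda'$ be the derivative of $\Lambda_\psi$ in the direction $\eta$. Suppose that $K(\psi+\epsilon\eta)\ne T_\Pi$ for all small $\epsilon$. Taking a limit of unit solutions in a complement of $T_\Pi$, we get
$$w\in K(\psi)\setminus T_\Pi\quad\text{with}\quad\Lambda'w\in\operatorname{im}\Lambda_\psi.$$

Regard the first diagonal entry minus the third as a function on the fixed points of full support. Let $\pi$ record its components along the characters $x^\tau$ with $|\tau|=2e$ and $0\le\tau_i\le e-2$. These characters do not occur in our list of classes, so $\pi\Lambda_\psi=0$.

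It therefore suffices to show that $\pi\Lambda'$ is injective on the interior solutions of the full-support equations, modulo radial fields. This condition involves only points of full support. We check it at an LV field with only column $0$ nonzero, so that $H_p(\psi)=\operatorname{diag}(\lambda_1,\dots,\lambda_n)$ with distinct $\lambda_i$. There the equations for each interior $\mu$ have maximal rank, with solutions (4). So injectivity at this field implies injectivity at nearby generic LV fields.

By (3), the off-diagonal entries of $H(\eta)$ lie in row $2$, and $H(\eta)_{21}=x_1\ell^{e-1}/e$. First-order perturbation of the eigenbasis gives
$$\frac{H(w)_{12}H(\eta)_{21}}{\lambda_1-\lambda_2}-\frac{H(w)_{32}H(\eta)_{23}}{\lambda_3-\lambda_2}$$
for the relevant entry of $\Lambda'w$. The solutions (4) do not depend on $\lambda$. Taking $\lambda_3$ large, we need only prove injectivity for the first summand. By (3) and (4),
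$$H(w)_{12}=\sum_\mu\frac{t_\mu\,\mu_2}{e(e-\mu_1)}x^\mu=x_0\cdots x_n\,h,\qquad 0\ne h\in S_{e-n-1}.$$
The first summand is killed by $\pi$ exactly when $h\ell^{e-1}=0$ in
$$\mathbb C[x]\big/\big(x_1^{e-3},\ x_i^{e-2}\ (i\ne1)\big).$$

This is the cohomology ring of a product of projective spaces of total dimension $(n+1)(e-3)-1$. The class of $h$ is nonzero, since $\deg h\le e-4$. By hard Lefschetz, used as in Stanley [S], $h\ell^{e-1}\ne0$ provided that
$$2(e-n-1)+(e-1)\le(n+1)(e-3)-1.$$
This reads $(n-2)e\ge n+1$, which holds.

This proves Theorem B. Together with Lemma 2 and Proposition 4, it proves Theorem A when $d=2$ or $n\ge3$. ∎

## 6. The plane

Let $n=2$ and $e\ge2$. Since $\dim W/T_F=d^2+4d-6$, Theorem LP gives $\dim K_F/T_F=3e-3$ for generic $F$.

### 6.1. Skew forms

For $w\in W$ define a skew form on $S_e$ by
$$Q_w(g,h)=\sum_p\frac{(g\,dh-h\,dg)_p(\dot p)}{\det A_p}.$$

The Euler–Jacobi formula for the system $F(x)=x$ applies to polynomials of degree $\le3d-4$. It gives $\sum_p g(p)h(p)/\det A_p=0$ for $g,h\in S_e$. So $C_F$ and $C_G$ are both isotropic for
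$$B(z,z')=\sum_p\frac{(\operatorname{tr}A_p)^2}{\det A_p}z_pz'_p .$$
Also $Q_w(g,h)=B(\hat g,\dot{\hat h})-B(\dot{\hat g},\hat h)$. Hence $Q_w=0$ for $w\in T_F$, and Lemma 2 gives
$$Q_w(D,D)=0\quad\text{for all }w\in U.\tag{5}$$

Say that a vector space $E$, with a linear map $w\mapsto Q_w$ to skew forms on $S_e$, has **property (R)** if for every $r\geq 0$ the set $\{w\ne0:\operatorname{rank}Q_w\le r\}$ is empty or has dimension at most $r-2$.

**Lemma 6.** *Suppose $E$ has property (R). Then a generic $g\in S_e$ lies in no subspace $D$ of codimension $k\ge1$ that satisfies (5) for some $k$-dimensional $U\subset E$.*

*Proof.* Let $c=\dim E\ge1$ and $j(g)=\dim\{w:Q_w(g,\cdot)=0\}$. Call $g$ *good* if $j(g)=0$. By (R), the pairs $(w,g)$ with $w\ne0$ and $Q_w(g,\cdot)=0$ form a set of dimension $\le s-2$. So $\{g:j(g)=j\}$ has dimension $\le s-2-j$ for $j\ge1$.

Let $Y=\{(g,h):Q_w(g,h)=0\text{ for all }w\}$. Its fibre over $g$ has dimension $s-c+j(g)$. So its part over good $g$ is irreducible of dimension $2s-c$, and the rest has dimension $\le2s-c-2$. The set $Y$ is invariant under $(g,h)\mapsto(h,g)$ and $(g,h)\mapsto(g+th,h)$. Hence the pairs in $Y$ for which $h$ or some $g+th$ is not good have dimension $\le2s-c-1$.

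For generic $g$ we may therefore choose $(g,h)\in Y$ with $ag+bh$ good for all $(a,b)\ne0$. Suppose $g\in D$. The map $U\to(S_e/D)^*$, $w\mapsto Q_w(g,\cdot)$, is injective, hence bijective. So $h\in D$. The determinant of the analogous map for $ag+bh$ is a binary form of degree $k\ge1$. It has a nontrivial zero, which contradicts goodness. ∎

Replacing $F$ by $F+hR$ does not change $K_F/T_F$ or $Q$, and it adds $(d+2)h$ to $\operatorname{div}F$. So we may assume that $\operatorname{div}F\in D$ is generic in $S_e$. By (5) and Lemma 6, the next proposition excludes $k>0$.

**Proposition 7.** *For generic $F$, the space $K_F/T_F$ has property (R).*

Property (R) is open, by semicontinuity of the dimensions of the projectivized rank loci. So it suffices to verify it for $K^\infty/T_\Pi$, where $K^\infty$ is some limit of $K_F$ along generic $F\to\Pi$. Since this quotient has dimension $3e-3$, only $r\le3e-2$ needs checking.

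### 6.2. The Camacho–Sad equations

**Lemma 8.** *Let $\psi$ be a regular sum of terms $(\nu,c)$ with $\nu\ge0$. For each $i$, every $w$ in a limit of $K_{\Pi+t\psi}$ satisfies*
$$\sum_{(\nu,c):\ \nu_i=1}\Big(dc_i-\sum_{l\ne i}(e-\nu_l)c_l\Big)\,w_{i,\nu}=0,\tag{6}$$
*where $w_{i,\nu}$ is the coefficient of $\prod_{l\ne i}x_l^{e-\nu_l}$ in $w_i$.*

*Proof.* Take $i=0$. The field $F=\Pi+t\psi$ leaves the three coordinate lines invariant. Let $\kappa$ be the sum, over the fixed points on $x_0=0$, of the normal eigenvalue divided by the tangential one. It extends holomorphically near $F$, and $d\kappa$ vanishes on $K_F$.

The Camacho–Sad formula says that $\kappa=1$ whenever the line is invariant. So $d\kappa(w)=d\kappa(q\partial_0)$, where $q=w_0|_{x_0=0}$. Equation (6) holds on $T_\Pi$, and modulo $T_F$ we may assume that $w$ has no monomials $x_k^d\partial_l$ with $k\ne l$. Then $x_1x_2$ divides $q$, and $q\partial_0$ does not change the eigenvalues at the two vertices.

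In the chart $(x,y,1)$, write the foliation as $xa\,\partial_x+b\,\partial_y$. At the other $e$ points of the line, the eigenvalues are $u=a$ and $v=b_y$. The perturbation $q(y)\partial_x$ gives $\dot x=-q/a$ and $\dot y=-b_x\dot x/b_y$, and
$$\dot u=2a_x\dot x+a_y\dot y+\theta,\qquad \dot v=b_{xy}\dot x+b_{yy}\dot y-\theta,\qquad \theta=\frac{(q'+a_y\dot x)b_x}{a-b_y}.$$
At $t=0$ we have $y^e=1$, $a=-1$, $a_x=a_y=b_x=b_{xy}=0$, $b_y=e$ and $b_{yy}=de/y$. So to first order in $t$, only terms with $\nu_0=1$ contribute. They do so through
$$a_x=t(c_0-c_2)y^{\nu_1},\qquad b_x=t(c_1-c_2)y^{\nu_1+1}.$$
Summing $\dot u/e+\dot v/e^2$ over $y^e=1$ selects the coefficient of $y^{e-\nu_1}$ in $q$, with the factor
$$\tfrac{2t}{d}\big(d(c_0-c_2)-(e-\nu_1)(c_1-c_2)\big).$$
Divide by $t$ and let $t\to0$. ∎

### 6.3. A limit of the kernels

Let $\psi_0$ be a generic LV field, and let $\eta$ be a sum of terms with $\nu\ge0$. Take successive limits of kernels in the Grassmannian: generic $F\to\Pi+t(\psi_0+\epsilon\eta)$, then $t\to0$, then $\epsilon\to0$. This gives a limit $K^\infty\subset K(\psi_0)$ that satisfies (6) for $\eta$.

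We now list generators of $K(\psi_0)/T_\Pi$. At points of full support, (3) is $x^\mu(p)$ times the endomorphism $c\mu^{\mathsf T}/e-\operatorname{diag}c$ of $\mathbb C^3/(1,1,1)$. The traceless part of $H_p(\psi_0)$ is represented by a matrix with rows $\lambda_j(\mathbf e_{j+1}-\mathbf e_{j+2})$, with indices modulo $3$. Every $\lambda$ occurs, since we may take $(a_{ij})$ to be this matrix. Choose the $\lambda_j$ algebraically independent over $\mathbb Q$.

The full-support equation says that $H_p(w)$ is trace-orthogonal to this matrix. In each class it reads
$$\sum_{(\mu,c)}\ \sum_j\lambda_j\mu_j(c_{j+1}-c_{j+2})=0.\tag{7}$$

Below, $\{i,k,j\}=\{0,1,2\}$ and triples are written in the order $(i,k,j)$. Lemma 5 leaves the following generators.

- For interior $\mu$, the term $P_\mu=(\mu,(\lambda_l\mu_l)_l)$.
- For $i\ne k$, the field
$$P_{ik}=x_kx_j^e\partial_i+z_{ik}\big((e-1,1,0),(1-e,1,0)\big),\qquad z_{ik}=\frac{\lambda_k-e\lambda_j}{(e-1)(\lambda_i+\lambda_k)}.$$
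It is obtained by solving (7) and $(E_{\{i,k\}})$. The latter equation is exact, because its blocks have size one.
- For $e\ge4$, the field $P'_j=x_j^2(a_ix_k^{e-1}\partial_i+a_kx_i^{e-1}\partial_k)$. By (7), the ratio
$$a_i/a_k=(2\lambda_j-(e-1)\lambda_i)/(2\lambda_j-(e-1)\lambda_k)$$
is transcendental.
- For $e=3$, some combinations of the three fields $x_k^2x_j^2\partial_i$.

Next we compute $Q$ at $\Pi$. At a point with support $J$, we have $\dot p_l=-w_l(p)/e$ for $l\in J$ and $\dot p_l=w_l(p)$ for $l\notin J$. The sum of $x^\tau/\det A_p$ over the points with support $J$ is $(-1)^{3-|J|}$ if $\tau\equiv0\pmod e$ and $\operatorname{supp}\tau\subset J$. Otherwise it is zero.

For monomials $x^\gamma,x^{\gamma'}\in S_e$, put $\sigma=\gamma+\gamma'$ and $\Delta=\gamma'-\gamma$. Summing over $J$ gives
$$-e\,Q_{(\mu,c)}(x^\gamma,x^{\gamma'})=\begin{cases}c\cdot\Delta&\text{if }\sigma+\mu=(e,e,e),\\ d\,(c\cdot\Delta)&\text{if }\mu_i=-1\text{ and }\sigma+\mu\in\{(0,e,2e),(0,2e,e)\},\\0&\text{otherwise.}\end{cases}$$
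Dropping the factor $-e$, we obtain all the nonzero components:

| Field | $\sigma$ | Value |
|---|---|---|
| $P_\mu$ | $(e,e,e)-\mu$ | $\sum_l\lambda_l\mu_l\Delta_l$ |
| $P_{ik}$ | $(1,e-1,e)$ | $d\Delta_i+z_{ik}(\Delta_k-(e-1)\Delta_i)$ |
| $P_{ik}$ | $(e+1,e-1,0)$ | $\Delta_i$ |
| $P_{ik}$ | $(1,2e-1,0)$ | $d\Delta_i$ |
| $P'_j$ | $(e+1,1,e-2)$ | $a_i\Delta_i+da_k\Delta_k$ |
| $P'_j$ | $(1,e+1,e-2)$ | $da_i\Delta_i+a_k\Delta_k$ |
| $P'_j$ | $(1,1,2e-2)$ | $d(a_i\Delta_i+a_k\Delta_k)$ |

The rank of one component is the number of $\gamma\le\sigma$ of degree $e$ at which its value is nonzero. For $P_\mu$, the value vanishes only when $\gamma=\gamma'$. So its rank is
$$e+1+\mu_0\mu_1+\mu_1\mu_2+\mu_2\mu_0,\quad\text{rounded down to an even number.}\tag{8}$$

### 6.4. Proof of Proposition 7 for $e\ge4$

Let $\eta$ be the sum of $x_i^2x_k^{e-1}\partial_i$ over $(i,k)=(0,2),(1,2),(2,1)$. Then (6) removes $P_{02}$, $P_{12}$ and $P_{21}$.

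Order the weights $\sigma$ lexicographically, with $\sigma_2$ first. By torus degeneration, the rank of a form is at least the rank of its leading component. Distinct generators have disjoint sets of weights. So the leading component of a nonzero combination is a multiple of that of one generator occurring in it. The leading components have the following ranks.

| Generators | Lower bound for the rank |
|---|---|
| $P_{20},\ P'_2$ | $4$ |
| $P'_0,\ P'_1$ | $2e-2$ |
| $P_{01},\ P_{10}$ | $2e$ |
| $P_\mu$, for the three permutations $\mu$ of $(e-2,1,1)$ | $3e-3$, and $10$ if $e=4$ |
| all other $P_\mu$ (there are none if $e=4$) | $4e-6$ |

The last bound holds because (8) is smallest, among the remaining interior exponents, at $(e-3,2,1)$.

The locus of rank $\le r$ meets the span of the generators with bound $>r$ only at $0$. So its dimension is at most the number of generators with bound $\le r$. For $r\le3e-2$ this number is at most $\max(r-2,0)$, except when $e=4$ and $r=10$.

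In that case there are nine generators, so it suffices to find one form of rank $\ge12$ in their span. The form of $P_{(2,1,1)}$ has rank $10$, and its kernel contains $x_0^3x_1$ and $x_2^4$. The form of $P_{10}$ pairs these two monomials nontrivially. Adding a small multiple of it gives rank $\ge12$.

### 6.5. Proof of Proposition 7 for $e=2,3$

For $e=2$, take $\eta=\sum_i(\mathbf e_i+\mathbf e_{i+1},\,\mathbf e_i+3\mathbf e_{i+1})$. In the $i$-th equation (6), the two factors are $0$ and $8$. So (6) removes the $P_{i,i-1}$ and leaves the three $P_{i,i+1}$.

For $e=3$, take $\eta=((1,1,1),c)$ with $c$ generic. Then (6) removes the monomials $x_k^2x_j^2\partial_i$. It leaves the six $P_{ik}$ and $P_{(1,1,1)}$.

Let $w\ne0$ be a combination of the remaining generators, and let $t_{ik}$ be the coefficient of $P_{ik}$. Put $y_{ik}=x_ix_k^{e-1}$. Let $M$ be the span of the monomials other than the $x_l^e$. The table in §6.3 gives
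$$Q_w=\sum_iu_i\wedge\ell_i+Q',\qquad\ell_i=\sum_kt_{ik}\,y_{ik}^*,$$
where $Q'$ is a form on $M$. The covector $u_i$ vanishes on $M$, with $u_i(x_i^e)=1-e$ and $u_i(x_l^e)=d$ for $l\ne i$. The $u_i$ are independent, and so are the nonzero $\ell_i$. Let $\varrho$ be the number of nonzero $\ell_i$ and let $M_0\subset M$ be their common kernel. Then
$$\operatorname{rank}Q_w=2\varrho+\operatorname{rank}Q'|_{M_0}.$$

**The case $e=2$.** If $\varrho=1$, then $Q'$ pairs $x_kx_j$ with $x_ix_j$, with coefficient $t_{ik}(3-2z_{ik})\ne0$. So the rank is always at least $4$. It equals $6$ generically. This gives (R).

**The case $e=3$.** Put $o=x_0x_1x_2$. The form of $P_{(1,1,1)}$ has rank $6$ and pairs $y_{ik}$ with $y_{ij}$. The other entries of $Q'$ are
$$Q'(y_{kj},o)=\alpha_{ik}t_{ik},\qquad Q'(y_{jk},y_{ij})=\alpha'_{ik}t_{ik},$$
where $\alpha_{ik}=4-2z_{ik}$ and $\alpha'_{ik}=4-4z_{ik}$ are nonzero.

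*If $\varrho\le1$*, then $w$ lies in one of three $3$-dimensional spaces, each containing $P_{(1,1,1)}$. For $\varrho=0$ the rank is $6$. For $\varrho=1$, the covector $Q'(\cdot,o)$ is nonzero on $M_0$, so the rank is at least $4$. The locus of rank $4$ thus has dimension at most $2$.

*If $\varrho=2$*, say $\ell_2=0$, then $w$ lies in a $5$-dimensional space, and $y_{20},y_{21}\in M_0$. If both are orthogonal to $o$, then $t_{12}=t_{02}=0$. In that case $y_{12}\in M_0$ and $Q'(y_{12},o)\ne0$. So the rank is always at least $6$.

When only $t_{01}$ and $t_{10}$ are nonzero, $Q'$ is nondegenerate on $\langle y_{12},o,y_{21},y_{02}\rangle\subset M_0$, so the rank is $8$. Hence the locus of rank $6$ has dimension at most $4$.

*If $\varrho=3$*, then $M_0$ is spanned by $o$ and the three vectors $t_{ik}y_{ij}-t_{ij}y_{ik}$. The rank is at least $6$. Equality forces, for all orderings $(i,k,j)$,
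$$\alpha_{ki}t_{ik}t_{ki}=\alpha_{ji}t_{ij}t_{ji},\qquad\alpha'_{ik}t_{ik}^2t_{ji}=\alpha'_{jk}t_{jk}^2t_{ij}.$$
If one of the $t_{ik}$ vanishes, the first equations make at least three of them vanish. If none vanishes, two equations of the first kind and one of the second are multiplicatively independent. Either way $(t_{ik})$ lies in a set of dimension at most $3$. So $w$ lies in a set of dimension at most $4$.

In total, the loci of rank $\le2$, $\le4$ and $\le6$ are respectively empty, of dimension $\le2$, and of dimension $\le4$. This gives (R) for $K^\infty/T_\Pi$.

Proposition 7 is proved. Hence the map $\Phi$ of Lemma 1 cannot exist, and Theorem A follows. ∎
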